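# Finiteness of special Lagrangian homology spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Calabi–Yau threefold contains only finitely many embedded special Lagrangian rational homology spheres in each homology class. Joyce assumed this finiteness in 1999, when he proposed counting them. It holds for every Kähler metric, the bound is locally uniform in the Calabi–Yau structure, and there is an analogue in all higher dimensions. For a rational Kähler class we also show that there are at most $\exp(Cv^2)$ Bohr–Sommerfeld special Lagrangians of volume less than $v$, whatever their topology.

## 1. Introduction

A *Calabi–Yau manifold* $(X,\omega,J,\Omega)$ is here a compact connected Kähler manifold of complex dimension $n\ge2$ with a nowhere vanishing holomorphic $n$-form. The metric may or may not be Ricci-flat. Lagrangians in $X$ are closed, connected and smoothly embedded. A Lagrangian $L$ is *special* if $e^{-i\theta}\Omega|_L$ is real for some constant $\theta\in[0,\pi)$.

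By McLean's theorem [Mc], a special Lagrangian with $b_1=0$ is isolated in the $C^1$ topology. Joyce [Jo1] therefore proposed to count the special Lagrangian rational homology spheres in a class $\gamma\in H_3(X;\mathbb Z)$, with weight $|H_1(L;\mathbb Z)|$. His definition supposes that there are finitely many. Isolation does not imply this, because an infinite sequence could converge to a singular current or to a multiple cover.

The best previous results I know of are the following.

* Thomas and Yau [TY] proved uniqueness of a special Lagrangian within a Floer-theoretic isomorphism class; see [Im2, Li] for extensions. This does not bound the number of classes that occur.
* Joyce [Jo2] studied limits with isolated conical singularities. Imagi [Im1] determined a full neighbourhood of certain such limits.
* Tsai and Wang [TW] excluded accumulation on a smooth special Lagrangian $Q$ of positive Ricci curvature, when $X$ is Ricci-flat.
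* Abouzaid and Imagi [AI] showed that unobstructed special Lagrangians $C^0$-close to a smooth $Q$ are unbranched when $\pi_1Q$ is virtually abelian. Under a degree bound they also treated groups without non-abelian free subgroups.

I know of no earlier general finiteness theorem for $n\ge 3$. The results below make no assumption about the limit.

**Theorem A.** *Let $X$ be a Calabi–Yau manifold of dimension $n\ge3$, and let $v>0$. The set $\mathcal S(v)$ of spin special Lagrangians with $b_1=b_2=0$ and volume less than $v$ is finite. Moreover,*
$$\sum_{L\in\mathcal S(v)}|H_1(L;\mathbb Z)|$$
*is bounded uniformly over all Calabi–Yau structures in a $C^\infty$ neighbourhood of the given one.*

Oriented 3-manifolds are spin, and the homology class of a special Lagrangian bounds its volume. This gives the first corollary.

**Corollary 1.1.** *A Calabi–Yau threefold contains only finitely many special Lagrangian rational homology spheres in each homology class. Their count with Joyce's weights is bounded on every compact family of Calabi–Yau structures.*

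Theorem A also answers the nearby problem of [AI] for this class of Lagrangians.

**Corollary 1.2.** *Let $Q\subset X$ be any closed set, for example a singular special Lagrangian, or a smooth one with arbitrary fundamental group. For each $v$ there is a neighbourhood of $Q$ in which every member of $\mathcal S(v)$ is contained in $Q$.*

Now suppose that $[\omega]$ is a real multiple of a rational class, as it always is on the quintic. Fix a principal $\mathbb R/\ell\mathbb Z$-bundle $W\to X$ with a connection $\alpha$ of curvature $\omega$. A Lagrangian $L$ is *Bohr–Sommerfeld* if $W|_L$ has a flat section. This is automatic when $H_1(L;\mathbb Z)=0$.

**Theorem B.** *There is a constant $C$ such that, for all $v\ge1$, the manifold $X$ contains at most $\exp(Cv^2)$ Bohr–Sommerfeld special Lagrangians of volume less than $v$. In particular, this bounds the number of special Lagrangian spheres.*

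Theorem B needs no spin or unobstructedness hypothesis. The bound in Theorem A is not effective. We do not treat immersed Lagrangians, nor Joyce's conjecture on how his count changes under deformation.

**Method.** If the Fukaya category had a homologically smooth generator, one would expect Lagrangians of bounded volume to lie in a moduli space of finite type [TV]. Such a space has finitely many rigid points. Generators are known only for special $X$, so we use an approximate substitute that always exists.

We attach to each Lagrangian a sheaf that records its Floer theory below a fixed energy $\delta$ (§4). The energy $\delta$ does not depend on the curvature or the topology of the Lagrangian. A volume bound then gives an $\varepsilon$-approximation of this sheaf by boundedly many standard pieces (§5). Counting the approximations over $\mathbb F_2$ proves Theorem B. For Theorem A we show, by an argument with valued fields, that rigidity and approximate finite type together force finiteness (§6). No pseudo-holomorphic curves are used.

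Several ideas come from elsewhere. Families of Darboux balls over the frame bundle and order-by-order quantization appear in [Ta]; see also [IK]. Doubling is due to Guillermou [Gu]. Barcodes are bounded by volumes in [CGG], and sheaves and Lagrangians are approximated by iterated cones in [GV, ABC].

## 2. Reduction to a symplectic statement

A *structure* on a closed connected manifold $X^{2n}$, $n\ge 2$, consists of a symplectic form $\omega$, a compatible almost complex structure $J$, and a nowhere vanishing $(n,0)$-form $\Omega$. A *grading* of a Lagrangian plane $\lambda$ is a number $\theta\in\mathbb R$ with $e^{-i\theta}\Omega|_\lambda$ real. A Lagrangian is graded if its tangent planes are graded continuously.

Given two graded planes, choose unitary coordinates in which $\lambda=\mathbb R^n$ and $\lambda'=\prod e^{i\beta_j}\mathbb R$ with $\beta_j\in[0,\pi)$. Their *index* is
$$\mu(\lambda,\lambda')=\frac{\beta_1+\dots+\beta_n+\theta-\theta'}{\pi}\in\mathbb Z. \tag{2.1}$$
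It depends only on the corresponding points of the universal cover of the Lagrangian Grassmannian. It is locally bounded, and it is locally constant where $\dim(\lambda\cap\lambda')$ is constant.

Call a sequence $L_1,\dots,L_N$ of graded Lagrangians with $|\theta|<4$ a *Thomas–Yau sequence* if they are pairwise transverse and
$$\mu(T_xL_i,T_xL_j)\ge1\qquad\text{for all } i<j \text{ and } x\in L_i\cap L_j .$$

**Theorem C.** *Fix a structure on $X$ and $v\ge1$. Consider Thomas–Yau sequences whose members have volume less than $v$.*

1. *If all $L_i$ are spin with $b_1=b_2=0$, then $\sum_i|H_1(L_i;\mathbb Z)|$ is bounded, uniformly in a neighbourhood of the structure.*
2. *If all $L_i$ are Bohr–Sommerfeld for a fixed $(W,\alpha)$, then $N\le\exp(Cv^2)$, with $C$ independent of $v$.*

Hamiltonian isotopies preserve the Bohr–Sommerfeld condition. Theorems A and B therefore follow from Theorem C and the following variant of the perturbation argument in [TY].

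**Lemma 2.1.** *Finitely many distinct special Lagrangians can be ordered, and moved by arbitrarily $C^\infty$-small Hamiltonian isotopies, so as to form a Thomas–Yau sequence.*

*Proof.* Order them so that $\theta_1\ge\dots\ge\theta_N$. By unique continuation, $L_i\cap L_j$ is nowhere dense in $L_i$ for $j\neq i$. Hence $Z_i=L_i\cap\bigcup_{j\ne i}L_j$ is a proper closed subset of $L_i$.

The first variation of $\theta$ under a Hamiltonian $f$ is, up to sign, the weighted Laplacian $|\Omega|^{-1}\operatorname{div}(|\Omega|\nabla f)$ on $L_i$. Its image consists of all functions of weighted mean zero. So we can choose $f_i$ whose first variation is positive on $Z_i$.

Flow $L_i$ by $f_i$ for time $t^i$, with $t>0$ small. For $i<j$, the intersection points of the moved $L_i$ and $L_j$ lie near $Z_i$. At these points the grading of $L_i$ exceeds that of $L_j$ by at least $ct^i-O(t^{i+1})>0$. A further small perturbation gives transversality and keeps this strict inequality. Then (2.1) gives $\mu>0$. ∎

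## 3. Background on sheaves

Let $V$ be a closed manifold and $k$ a field. A *sheaf* is an object of $D^b(k_V)$. We write $\operatorname{ss}F\subset S^*V$ for its microsupport at infinity, and regard $\mu hom$ as living on $S^*V$. We use the following standard results.

**(S1)** [KS, 5.1.3, 6.5.4]. In an exact triangle, each microsupport lies in the union of the other two. Microsupports are involutive. In particular, $\operatorname{ss}F$ is not contained, near any of its points, in a submanifold of dimension less than $\dim V-1$.

**(S2)** [GKS, Ku]. The flow $\psi_s$ of a contact Hamiltonian $H$ acts on sheaves by equivalences, with $\operatorname{ss}(\psi_sF)=\psi_s(\operatorname{ss}F)$. The sheaf $\psi_sF$ depends only on $H$ near the trajectory of $\operatorname{ss}F$, and the same holds for microsheaves. An inequality $H\le H'$ gives a continuation morphism between the time-one images, and these morphisms are compatible with composition. For $H\ge0$ and $s\ge 0$, the cone of $F\to\psi_sF$ has microsupport at infinity in $\operatorname{supp}H$.

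**(S3)** [GKS, Ku, KL]. The complex $R\mathrm{Hom}(\psi_sF,G)$ does not change as long as $\psi_s(\operatorname{ss}F)\cap\operatorname{ss}G=\emptyset$. Suppose that $H>0$ and that this disjointness holds for $0<|s|\le\epsilon$. Then $R\mathrm{Hom}(F,G)\cong R\mathrm{Hom}(\psi_{-\epsilon}F,G)$, and Sato's exact triangle takes the form
$$R\mathrm{Hom}(\psi_\epsilon F,G)\to R\mathrm{Hom}(\psi_{-\epsilon}F,G)\to R\Gamma\,\mu hom(F,G).$$
Only the disjointness is needed here, not constructibility.

**(S4)** [Gu, NS, KL]. A simple microsheaf on a closed connected Legendrian $\Lambda\subset S^*V$ determines a grading of $\Lambda$ relative to the vertical polarization. Every grading arises in this way if $k=\mathbb F_2$, or if $\Lambda$ and $V$ are spin. Every such microsheaf is the microlocalization along $\Lambda$ of a sheaf whose microsupport at infinity is $\Lambda$ together with a disjoint small push-off.

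**(S5)** [KS, §7.5], [Ik], [IK, §6]. Suppose that $F$ and $G$ are simple along Legendrians $\Lambda$ and $\Lambda'$ meeting cleanly along a connected $Z$. Then $\mu hom(F,G)|_Z$ is a rank one local system placed in degree $\mu(T\Lambda,T\Lambda')$. It is unchanged when the pair is deformed through cleanly intersecting pairs. For $F=k_{\{t\ge f\}}$ and $G=k_{\{t\ge g\}}$, the degree is the Morse–Bott index of $g-f$.

**Lemma 3.1.** *Let $H\ge0$. Suppose that $\psi_s(\operatorname{ss}F)$ meets $\operatorname{ss}G$ for only finitely many $s\in[0,a]$, all in $(0,a)$, and only at points where $H>0$. Then $R\mathrm{Hom}(\operatorname{Cone}(F\to\psi_aF),G)$ is an iterated extension of the complexes $R\Gamma\,\mu hom(\psi_sF,G)[-1]$ for these $s$.*

*Proof.* By the octahedral axiom and (S3), it suffices to treat a short interval around one crossing time, which we move to $0$. Choose a strictly positive $H'\ge H$ that equals $H$ near the intersection. For small $\epsilon$, the linear interpolation from $H$ to $H'$ creates no intersections at times $0<|s|\le\epsilon$. So the outer arrows in
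$$\psi'_{-\epsilon}F\to\psi_{-\epsilon}F\to\psi_\epsilon F\to\psi'_\epsilon F$$
become isomorphisms under $R\mathrm{Hom}(-,G)$. Apply (S3) to $H'$. ∎

Now let $V\to P$ be a principal bundle with group $\mathbb T=\mathbb R/\ell\mathbb Z$. Write $T_c$ for the action of $c\in\mathbb R$ and $\tau:T^*V\to\mathbb R$ for its Hamiltonian. We identify $Y=\{\tau=1\}$ with an open subset of $S^*V$.

Sheaves microsupported in $\{\tau\ge0\}$ carry Tamarkin's natural morphisms $t_c:F\to T_cF$ for $c\ge0$. When $\operatorname{ss}F\subset Y$, these are continuation morphisms and (S3) applies to them. Call $F$ *$c$-torsion* if $t_c=0$ on $F$. Call $F$ and $G$ *$c$-close* if there are morphisms $F\to T_cG$ and $G\to T_cF$ whose composites in both orders are $t_{2c}$.

The following facts are formal consequences of the long exact sequences of a triangle. Torsion constants add under extensions, and closeness satisfies the triangle inequality. If $f:F\to G$ and $g:G\to T_cF$ compose to $t_c$ in both orders, then $\operatorname{Cone}f$ is $2c$-torsion. Conversely, if $\operatorname{Cone}f$ is $c$-torsion, then $F$ and $G$ are $2c$-close.

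We need one more standard estimate.

**(S6)** [AsI1, AsI2]. Suppose that a sheaf on $U\times\mathbb T\times I$, with $I$ an open interval containing $[0,1]$, is microsupported in $\{|\varsigma|\le c\tau\}$. Here $c>0$ and $\varsigma$ is the covector along $I$. Then its restrictions at $0$ and $1$ are $Cc$-close, for an absolute constant $C$.

## 4. A sheaf for each Lagrangian

Fix a structure and a bundle $(W,\alpha)$ with $0<\ell\le1$. A constant is *uniform* if it can be chosen once for all structures near a given one, independently of $\ell$, of $W$ and of the Lagrangians considered. The letter $C$ denotes uniform constants.

### 4.1 Geometry

Let $\pi:P\to X$ be the $SU(n)$ frame bundle and let $V=\pi^*W$. For nearby structures we identify the frame bundles. Write $P_Z=\pi^{-1}(Z)$ for $Z\subset X$. Since $SU(n)$ is 2-connected, $P_L$ has the same fundamental group as $L$, and the same cohomology in degrees at most 2. Since $c_1(X)=0$, the manifold $V$ is spin.

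Moser's argument gives a smooth family of Darboux charts $e_p:\mathbb B\to X$, $p\in P$, with $e_p(0)=\pi(p)$ and $de_p(0)=p$. Here $\mathbb B\subset\mathbb C^n$ is the ball of a small uniform radius $2r$. For $y\in\mathbb R^n$ put $\rho=|y|^2/r^2$, and let $\mathbb D=\{\rho\le3\}\subset\mathbb R^n$.

Parallel transport along radii lifts the charts to an equivariant map $\mathrm{ev}:V\times\mathbb B\to W$. We have
$$\mathrm{ev}^*\alpha=j+\lambda_0,$$
where $\lambda_0$ is the radial Liouville form of $\mathbb B$ and $j$ is the component along $V$. Thus $j$ is an equivariant map $V\times\mathbb B\to Y$ over $V$. Its derivative along $\mathbb B$ at $0$ sends $z$ to $\omega(pz,d\pi(\cdot))$, so it is injective. For small $r$, therefore, $j$ is an embedding and each $\mathrm{ev}(\cdot,z)$ is a submersion.

The quotient $\bar Y=Y/\mathbb T$ is $T^*P$ with its symplectic form twisted by $\pi^*\omega$. The induced embedding $\bar\jmath:P\times\mathbb B\to\bar Y$ depends only on $\omega$ and the charts. This is why our constants do not depend on $W$ or $\ell$.

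Since $\lambda_0$ vanishes on $\mathbb D$, the symplectic form restricts on $\Sigma=\bar\jmath(P\times\mathbb D)$ to the pullback of $\omega$ under the submersion $(p,y)\mapsto e_p(y)$. The fibres of this submersion have dimension $\dim P-n=\operatorname{codim}\Sigma$. So $\Sigma$ is coisotropic, with reduction $X$. On each fibre, $y$ is a submersion.

Let $L$ be Bohr–Sommerfeld, with flat section $\tilde L\subset W$. Then
$$\Lambda_L=j\big(\mathrm{ev}^{-1}(\tilde L)\cap(V\times\mathbb D)\big)\cong P_L\times\mathbb D$$
is a Legendrian in $Y$. It maps bijectively onto the preimage of $L$ in $\Sigma$. By the coarea formula, this preimage has volume at most $C\operatorname{Vol}L$.

*Gradings.* For a Lagrangian plane $\lambda\subset TX$, let $\hat\lambda\subset T\Sigma$ be its preimage. If $N$ is the characteristic distribution of $\Sigma$, then $\hat\lambda=\lambda\oplus N$ in a symplectic splitting $T\bar Y=TX\oplus(N\oplus N^*)$.

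The tangent planes $\lambda_p$ of the disc $e_p(\mathbb D)$ have a continuous grading that vanishes at $y=0$. The planes $\hat\lambda_p$ meet the vertical exactly in $T\mathbb D$, which has constant dimension. So they too have a continuous grading, fixed by requiring index zero against the vertical. Matching these two gradings lifts $\lambda\mapsto\hat\lambda$ to a continuous map of graded planes that preserves $\mu$. In particular, a grading of $L$ gives a grading of $\Lambda_L$.

*Closing up.* Choose an embedded Legendrian sphere $S\subset(\mathbb B\times\mathbb R,\,dt+\lambda_0)$ that contains $\mathbb D\times\{0\}$ and has all Reeb chords shorter than $\ell$. A thin flying saucer with a flat bottom will do. The manifold
$$\{(\tilde p,z,t)\in V\times S:\ \mathrm{ev}(\tilde p,z)+t\in\tilde L\}\cong P_L\times S^n$$
is mapped by $j$ to a closed Legendrian containing $\Lambda_L$. It is embedded, because two points with the same image would give a chord of $S$ with length in $\ell\mathbb Z$. The grading extends to it, since $n\ge2$.

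### 4.2 Moving the Legendrian

Fix a smooth $h:[0,\infty)\to[0,1]$ with $h(0)=1$, $h'<0$ on $[0,1)$, and $h=0$ on $[1,\infty)$. Put
$$h_1(\rho)=\tfrac12\big(h(\rho)+h(\rho/2)\big).$$
A *profile* is a function $bh+b'h_1$ with $|b|,|b'|\le3\delta$, where $\delta>0$ is a small uniform constant.

Extend $y$ smoothly from $\Sigma$ to $\bar Y$, and extend $\rho=|y|^2/r^2$ accordingly. Let $H_f$ be $f(\rho)$ times a fixed compactly supported cutoff, with values in $[0,1]$ and equal to 1 near $\Sigma$. Let $\varphi^f$ be its time-one flow, lifted to $Y$.

Near $\Sigma$ these flows are reparametrizations of the flow of $\rho$, so $\varphi^f\varphi^g=\varphi^{f+g}$ there. At a critical point of $f(\rho)$, the lift $\varphi^f$ acts as $T_{f(\rho)}$. Put $\Lambda_L[f]=\varphi^f(\Lambda_L)$.

Let $L'$ be either transverse to $L$, or equal to $L$ with the same grading and section. For a component $Z$ of $L\cap L'$, let $\mu(Z)$ be the index of $(TL,TL')$ along $Z$. Let $\mathcal A(Z)=\tilde L-\tilde L'\in\mathbb T$ be the difference of the sections over $Z$. Both vanish when $L'=L$.

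**Lemma 4.1.** *For a uniform small $\delta$ and any profiles $f,g$, the set $\Lambda_L[f]\cap T_c\Lambda_{L'}[g]$ consists of the points lying over a component $Z$ of $L\cap L'$ at which*
$$\big(y=0\ \text{ or }\ (f-g)'(\rho)=0\big)\quad\text{and}\quad c\equiv(f-g)(\rho)+\mathcal A(Z)\pmod\ell .$$
*If $(f-g)'(0)\ne0$, the part with $y=0$ is a clean intersection, diffeomorphic to $P_Z$. Its index is $\mu(Z)$ if $(f-g)'(0)<0$, and $\mu(Z)+n$ if $(f-g)'(0)>0$.*

*Proof.* Applying $\varphi^{-g}$, we may take $g=0$. The Hamiltonian vector fields of $y_1,\dots,y_n$ are independent modulo $T\Sigma$, since $y$ is a submersion on the characteristic leaves. So along $\Sigma$ the Hamiltonian vector field of $\rho$ has norm at most $C|y|$ and normal component at least $|y|/C$. For $z\in\Sigma$ with $\rho\le2$, and uniformly small $t$, its flow $\phi_t$ therefore satisfies
$$\operatorname{dist}(\phi_tz,\Sigma)\ge|t||y|/C-C't^2|y|\ge|t||y|/2C .$$
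Taking $t=f'(\rho)$ proves the first assertion.

Linearize this estimate at $y=0$, where $\phi_t$ fixes $\{y=0\}$ pointwise. For $t\neq 0$ we get
$$d\phi_t(\hat\lambda)\cap\hat\lambda'=\hat\lambda\cap\hat\lambda'\cap\ker dy.$$
This proves cleanness, and shows that the index is constant for each sign of $t$. At $t=0$ the index is $\mu(Z)$. The Hessian of $\rho$ is semidefinite, and has rank $n$ on $\hat\lambda\cap\hat\lambda'\supset N$. So as $t$ leaves $0$, exactly $n$ of the angles in (2.1) leave $0$ modulo $\pi$, all in the same direction. They add $0$ or $n$ to the index, with the signs fixed by the last sentence of (S5). ∎

### 4.3 The construction

Take $\delta<1/10$ with $\delta\notin\mathbb Q\ell$. We work in one of two settings.

* **(a)** $k=\mathbb F_2$ and $\ell=1$.
* **(b)** $k=\mathbb C$, and all Lagrangians are spin with $b_1=b_2=0$. Here $\ell$ may be far smaller than $\delta$.

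A *brane* is a graded Bohr–Sommerfeld Lagrangian $L$ with $|\theta|<4$, a flat section, and a simple microsheaf of the right grading on the closed Legendrian of §4.1. Such a microsheaf exists by (S4). A brane can be *twisted* by tensoring its microsheaf with a character of $\pi_1L$.

By (S4) the microsheaf comes from a sheaf $\mathcal L$ such that $\operatorname{ss}\mathcal L\subset Y$ is a closed embedded Legendrian. Write $\mathcal L[f]$ for the microsheaf transported to $\Lambda_L[f]$.

Let $f_-,f_+$ be profiles such that $f_+-f_-$ is a positive multiple of $h$ or $h_1$, and $f_+(0)-f_-(0)\notin\ell\mathbb Z$. By Lemma 4.1 the two *sheets* $\Lambda_L[f_\pm]\cap\{f_-<f_+\}$ are disjoint. A *double with profiles $(f_-,f_+)$* is a sheaf whose microsupport at infinity is the closure of these sheets, and which is microlocally $\mathcal L[f_-][1]$ on the bottom sheet and $\mathcal L[f_+]$ on the top sheet.

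**Proposition 4.2.** *Every brane $L$ has a double $F_L$ with profiles $(0,\delta h)$ and the following properties.*

1. *$F_L$ is $2\delta$-torsion, but not $c$-torsion for any $c<\delta$.*
2. *$\mathrm{Hom}(F_L,T_cF_{L'})=0$ for almost every $c$ in each of two cases: $L$ and $L'$ are transverse with all indices at least 1, or $L'$ is the twist of $L$ by a nontrivial character.*
3. *In setting (b), $\mathrm{Ext}^q(F_L,T_cF_L)=0$ for $q=1,2$ and almost every $c$.*

*Proof.* **Step 1: thin doubles.** Choose a cutoff $\zeta:Y\to[0,1]$, equal to 1 near $\Lambda_L\cap\{\rho\le1\}$, whose support meets $\operatorname{ss}\mathcal L$ only within $\Lambda_L$. Let $\psi_s$ be the flow of $H=\zeta H_h$.

Take $a=\delta/N_L$, with $N_L$ a large integer. We require that $2a<\ell$, and that $\psi_s=\varphi^{sh}$ near $\Lambda_L\cap\{\rho\le1\}$ for $0\le s\le2a$. The rest of $\operatorname{ss}\mathcal L$ is fixed by $\psi_s$. The integer $N_L$ is not uniform, and it enters no estimate. Put
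$$D_0=\operatorname{Cone}(\mathcal L\to\psi_a\mathcal L),\qquad D_i=(\varphi^{ah})^iD_0\quad(0\le i<N_L).$$
By (S2) and Lemma 4.1, $D_i$ is a double with profiles $(iah,(i+1)ah)$. Since $0\le H\le1$, the continuation morphisms $\mathcal L\to\psi_a\mathcal L\to T_a\mathcal L$ compose to $t_a$ in both orders. So $D_0$, and likewise each $D_i$, is $2a$-torsion.

By (S2), $\psi_aD_0\cong D_1$. The octahedral axiom therefore gives an exact triangle
$$D_0\to\operatorname{Cone}(\mathcal L\to\psi_{2a}\mathcal L)\to D_1\to D_0[1].$$
The second term has no microsupport on the common sheet of $D_0$ and $D_1$. Transporting the last arrow, we get morphisms $\xi_i:D_i\to D_{i-1}[1]$ that are microlocal isomorphisms along the common sheets.

**Step 2: morphisms out of a thin double.** Let $G$ be a double for $L'$ with profiles $(f_-,f_+)$. Assume that for $s\in[ia,(i+1)a]$ each function $sh-f_\pm$ either is zero or has nonvanishing derivative on $[0,1)$.

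*Claim. For almost every $c$, the complex $R\mathrm{Hom}(D_i,T_cG)$ is an iterated extension of complexes*
$$R\Gamma(P_Z;\mathcal E)[-\mu(Z)-d]. \tag{4.1}$$
*There is one for each component $Z$ of $L\cap L'$, each sign, and each solution $s\in(ia,(i+1)a)$ of*
$$s\equiv c+f_\pm(0)-\mathcal A(Z)\pmod\ell. \tag{4.2}$$
*Here $\mathcal E$ is a rank one local system, and $d$ is given by the table below. If $L'$ is the twist of $L$ by a character $\chi$, possibly trivial, then $\mathcal E=\chi$ in the first column.*

| | $sh-f_\pm$ decreasing | $sh-f_\pm$ increasing |
|---|---|---|
| bottom sheet of $G$ | $d=0$ | $d=n$ |
| top sheet of $G$ | $d=1$ | $d=n+1$ |

To prove this, write $D_i$ as the cone of a continuation morphism for the conjugated Hamiltonian. By Sard's theorem, two smooth Legendrians $\Lambda$ and $T_c\Lambda'$ are disjoint for almost every $c$. So we may assume that the stationary part of the microsupport misses $T_c\operatorname{ss}G$. The moving part is $\Lambda_L[sh]\cap\{\rho<1\}$. By Lemma 4.1, for almost every $c$ it meets $T_c\operatorname{ss}G$ only along $y=0$, at the times (4.2). Lemma 3.1, Lemma 4.1 and (S5) now give (4.1) and the table.

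It remains to identify $\mathcal E$, and we may assume $\chi$ trivial. The pairs of profiles with $(f-g)'(0)<0$ form a convex set. So by (S5), the same $\mathcal E$ occurs throughout the first column. Take $i=0$, $G=D_0$ and a small generic $c>0$. Then (4.2) has exactly one solution, and (S3) gives
$$R\mathrm{Hom}(D_0,D_0)\cong R\mathrm{Hom}(D_0,T_cD_0)\cong R\Gamma(P_L;\mathcal E).$$
The identity of $D_0$ gives a nonzero section, so $\mathcal E$ is trivial. This proves the claim.

**Step 3: stacking the thin doubles.** We construct doubles $F^{(i)}$ with profiles $(0,iah)$ and exact triangles
$$F^{(i-1)}\to F^{(i)}\to D_{i-1},$$
starting from $F^{(0)}=0$ and $F^{(1)}=D_0$.

Given $F^{(i)}$, we want to lift $\xi_i$ to a morphism $D_i\to F^{(i)}[1]$. The obstruction lies in $\mathrm{Ext}^2(D_i,F^{(i-1)})$. By Lemma 4.1, $\operatorname{ss}D_i$ meets $T_c\operatorname{ss}F^{(i-1)}$ only for a discrete set of $c$. So by (S3) we may replace $F^{(i-1)}$ by $T_cF^{(i-1)}$ with $c>0$ small and generic, and apply Step 2.

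In setting (a), equation (4.2) has no solutions. In setting (b), all terms come from the first column, so they are $R\Gamma(P_L;\mathbb C)$ or $R\Gamma(P_L;\mathbb C)[-1]$. These have no cohomology in degree 2, because $b_1=b_2=0$. In both settings the lift exists. Let $F^{(i+1)}$ be its fibre.

The lift is a microlocal isomorphism along the common sheet where $0<\rho<1$. That part of the sheet is therefore absent from $\operatorname{ss}F^{(i+1)}$. The remaining part, where $y=0$, is disjoint from the other sheets because $a\notin\mathbb Q\ell$. It is absent by involutivity. The bottom and top sheets are unaffected, so $F^{(i+1)}$ is a double.

Put $F_L=F^{(N_L)}$. It is an iterated extension of the $D_i$, so it is $2\delta$-torsion. Moreover, Step 2 computes $R\mathrm{Hom}(F_L,T_cG)$, with $s$ now ranging over $(0,\delta)$.

**Step 4: properties 2 and 3.** Take $G=F_{L'}$. Only $d=0$ and $d=n+1$ occur. If all indices are at least 1, every term (4.1) lies in positive degrees. For a nontrivial twist the same holds, because $H^0(P_L;\chi)=0$. This proves property 2. If $L'=L$ in setting (b), no term has cohomology in degree 1 or 2. This proves property 3.

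**Step 5: the lower bound on torsion.** Steps 1–3 apply equally to $h_1$ and $3\delta$, with $[0,2)$ in place of $[0,1)$. Move the resulting double by $\varphi^{-\delta h_1}$. This gives a double $G$ for $L$ with profiles $(-\delta h_1,2\delta h_1)$. For $0\le s\le\delta$ we have
$$(sh+\delta h_1)'<0\quad\text{and}\quad(sh-2\delta h_1)'>0\qquad\text{on the closed interval }[0,1].$$
Consider the $\ell$-periodic persistence module $M(c)=\mathrm{Hom}(F_L,T_cG)$. Its bars are bounded, because $F_L$ is torsion.

By Lemma 4.1, $\operatorname{ss}F_L$ meets $T_c\operatorname{ss}G$ only for $c\equiv2\delta,\delta,-\delta,-2\delta$, and then cleanly along $P_L$. The corresponding sheaves $\mu hom$ lie in degrees $-1,0,n,n+1$ respectively. By (S3), the kernel of $M(c-\epsilon)\to M(c+\epsilon)$ is a quotient of $H^{-1}R\Gamma\,\mu hom$. Hence at most one bar ends in each period.

On the other hand, Step 2 gives
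$$\dim M(c)=\#\{s\in(0,\delta):s\equiv c-\delta\}$$
for almost every $c$. There is no cancellation: in setting (a) at most one term has cohomology in degrees at most 1, and in setting (b) no term has cohomology in degree $\pm1$. Thus $\int_0^\ell\dim M(c)\,dc=\delta$.

It follows that there is exactly one bar modulo $\ell\mathbb Z$, and that it has length $\delta$. So $F_L$ is not $c$-torsion for $c<\delta$. ∎

## 5. Finite models

Fix a smooth triangulation of $P$ such that the closed star of each vertex $w$ lies in a coordinate ball $U_w$. Radial parallel transport gives sections $s_w$ of $V$ over $U_w$ with $s_w^*\alpha$ uniformly bounded.

Let $\Delta$ be a closed top-dimensional simplex, with vertices $w_i$ and barycentric coordinates $b_i$. Lift each $s_{w_i}-s_{w_0}$ to a uniformly bounded real function $f_i$ on $\Delta$, and put
$$s_\Delta=s_{w_0}+\sum_i b_if_i .$$
Then $s_\Delta-s_{w_0}$ is uniformly Lipschitz. On a common face, $s_\Delta-s_{\Delta'}$ is affine, since any two real lifts of $s_w-s_{w'}$ differ by a constant.

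For each integer $m\ge1$, fix a linear subdivision of mesh at most $1/m$. For each open simplex $\sigma$ of it, choose a $\Delta\supset\sigma$. Let $G(\sigma,I)$ be the proper direct image of the constant sheaf under
$$\sigma\times I\to V,\qquad(p,t)\mapsto s_\Delta(p)+t .$$
Let $\mathcal G_m$ be the finite family of all sheaves $G(\sigma,[b,b'))[q]$ with $b<b'$ in $\frac1m\mathbb Z$ and $|b|,|b'|,|q|\le C_0$. The uniform constant $C_0$ is fixed in the proof of Proposition 5.2. The set of labels $(\sigma,b,b',q)$ does not depend on the structure or on $W$.

Since $T_\ell$ is the identity, $u=t_\ell$ acts on all Ext groups between torsion sheaves.

**Lemma 5.1.** *For $G,G'\in\bigcup_m\mathcal G_m$, the $k[u]$-module $\mathrm{Ext}^*(G,G')$ is finite-dimensional over $k$. Its number of generators and its range of degrees are bounded in terms of the two labels alone.*

*Proof.* We may assume that the simplices $\Delta$ and $\Delta'$ meet. Extend their transition function affinely to $\Delta'$. This trivializes $V$ over $\Delta\cup\Delta'$. Up to shift, $G$ and $G'$ are then the direct images of constant sheaves $A$ and $A'$ on two bounded locally closed polyhedra in $(\Delta\cup\Delta')\times\mathbb R$. Hence
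$$\mathrm{Ext}^*(G,G')=\bigoplus_{c\in\ell\mathbb Z}\mathrm{Ext}^*(A,T_cA').$$
This sum is finite, and $u$ acts by the continuation morphisms.

The pair of polyhedra varies in a semialgebraic family, whose parameters are $c$ and the coefficients of the affine function. By Hardt's triviality theorem [Ha], the parameter space has a finite semialgebraic partition over whose pieces the family is topologically trivial. So the $c$-line splits into boundedly many points and intervals. On each of them $\mathrm{Ext}^*(A,T_cA')$ has bounded dimension and degrees, and the continuation morphisms are isomorphisms. This bounds the number of generators. ∎

**Proposition 5.2.** *For every $m$, the sheaf $F_L$ is $(C/m)$-close to an iterated extension of at most $C_m\operatorname{Vol}L$ members of $\mathcal G_m$. The constants are uniform, and $C$ is independent of $m$.*

*Proof.* Put $F=F_L$ and $\varepsilon=1/m$.

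*Restriction to a circle.* Consider the projection of the two sheets to $P$. Almost every $p\in P$ is a regular value, avoids the image of the edge $\{\rho=1\}$, and has the property that the points above it have distinct images in the circle $V_p$. Let $N(p)$ be the number of these points. By the area formula and §4.1,
$$\int_PN(p)\,dp\le C\operatorname{Vol}L. \tag{5.1}$$

For such $p$, the sheaf $F|_{V_p}$ has $N(p)$ singular covectors, all with $\tau>0$, each with a one-dimensional microstalk. The degrees of these microstalks are uniformly bounded. Indeed, the graded planes with $|\theta|\le4$ form a compact set, as do their images under $\lambda\mapsto d\varphi^{sh}(\hat\lambda)$, and $\mu$ is locally bounded.

Since $F$ is $2\delta$-torsion, $F[1]$ is a summand of $\operatorname{Cone}t_{2\delta}$. So the stalks of $F|_{V_p}$ are finite-dimensional. Its cohomology sheaves correspond to nilpotent representations of a cyclic quiver. Hence $F|_{V_p}$ is a direct sum of at most $N(p)$ direct images of sheaves $k_{[b,b')}[q]$, with $0\le b<\ell$, $b'-b\le2\delta$ and $|q|\le C$.

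*Restriction to a simplex.* Let $F_\sigma$ be the restriction of $F$ to $V|_\sigma$, extended by zero. Take a ball of radius comparable to $\varepsilon$ with $\sigma\subset U\subset U_{w_0}$. By (5.1), $U$ contains a point $p$ as above with $N(p)\le C\varepsilon^{-\dim P}\operatorname{Vol}L$.

In the trivialization $s_{w_0}$, the $P$-component of every covector in the microsupport of $F$ has norm at most $C\tau$. Pull $F$ back along the linear contraction of $U$ to $p$. This map is non-characteristic, and the pullback satisfies (S6) with $c=C\varepsilon$. So over $U$, the sheaf $F$ is $C\varepsilon$-close to $k_U\boxtimes F|_{V_p}$.

Restrict to $\sigma$ and extend by zero. Then replace $s_{w_0}$ by $s_\Delta$; their difference oscillates by at most $C\varepsilon$ on $\sigma$. Finally round the endpoints of the intervals to $\varepsilon\mathbb Z$. We find that $F_\sigma$ is $C\varepsilon$-close to a direct sum of at most $N(p)$ members of $\mathcal G_m$.

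*Assembling the simplices.* The skeleton filtration expresses $F$ as an iterated extension of the $\dim P+1$ sheaves $\bigoplus_{\dim\sigma=i}F_\sigma$.

Suppose that $A\to B\to E$ is an exact triangle, and that $A'$ and $E'$ are $c$-close to $A$ and $E$, with $c\in\varepsilon\mathbb Z$. Pull the extension back along $T_{-c}E'\to E$, and push it out along $A\to T_cA'$. Both morphisms have $4c$-torsion cones. So $B$ is $16c$-close to an extension of $T_{-c}E'$ by $T_cA'$.

Apply this $\dim P$ times. The total error and the total translation are at most $C\varepsilon$. A large uniform $C_0$ therefore accommodates all the pieces. ∎

**Proof of Theorem C(2).** Rescale $\omega$ so that $\ell=1$, and use setting (a). Fix $m$ with $C/m<\delta/8$ in Proposition 5.2. Let $M$ bound $\dim\mathrm{Ext}^1(G,G')$ for $G,G'\in\mathcal G_m$.

An iterated extension of $i$ members of $\mathcal G_m$ can be extended by one more member in at most $|\mathcal G_m|\,2^{Mi}$ ways. So the number of isomorphism classes of iterated extensions of at most $C_mv$ members is at most
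$$\prod_{0\le i\le C_mv}\big(1+|\mathcal G_m|\,2^{Mi}\big)\le\exp(C'v^2).$$

Suppose that $L_i$ and $L_j$, with $i<j$, had isomorphic models. Then $F_{L_i}$ and $F_{L_j}$ would be $c$-close for every $c\ge\delta/4$. By Proposition 4.2(2), we can choose such a $c<\delta/2$ with $\mathrm{Hom}(F_{L_i},T_cF_{L_j})=0$. Then $F_{L_i}$ is $2c$-torsion, contradicting Proposition 4.2(1). ∎

## 6. Rigid objects

In Theorem C(1), the period $\ell$ must tend to zero, and counting models no longer works. We argue instead with a limit of the models. Rigidity makes the limit isomorphic to a small deformation of itself. We choose a deformation that imitates an independent second limit, and Proposition 4.2(2) forbids such an isomorphism.

### 6.1 Valued fields

For a field $\kappa$ of characteristic zero, the *Hahn field* $K=\kappa((T^{\mathbb R}))$ consists of the series with well-ordered support. Write $\operatorname{val}$ for its valuation and $O$ for its valuation ring. Limits of sequences are taken along a fixed non-principal ultrafilter.

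**Lemma 6.1.** *There are a Hahn field $K'=\kappa'((T^{\mathbb R}))$, with $\kappa'\supset\kappa$ algebraically closed, and an $O$-algebra homomorphism $O^{\mathbb N}\to O'$, written $(x_i)\mapsto x_\infty$, such that $\operatorname{val}x_\infty=\lim_i\operatorname{val}x_i$.*

*Proof.* Divide $O^{\mathbb N}$ by the prime ideal of sequences with limit valuation $\infty$. Let $K^*$ be an algebraic closure of the fraction field, with the valuation extended. Its value group is $\mathbb R$.

By Hensel's lemma and Zorn's lemma, $\kappa$ extends to a field of representatives $\kappa'\subset K^*$ for the residue field. Any $\kappa$-basis of $\kappa'$ is orthonormal over $K$. So the compositum $\kappa'K$ is the same valued field inside $K^*$ and inside $\kappa'((T^{\mathbb R}))$. Both are immediate extensions of it, and the second is maximal. In residue characteristic zero the maximal immediate extension is unique [Ka]. So $K^*$ embeds in $\kappa'((T^{\mathbb R}))$ over $K$. ∎

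**Lemma 6.2.** *Let $\kappa$ be algebraically closed, let $x_i\in O^M$ be a sequence, and let $\mathcal F\subset O[x,y]$ be a finite set of polynomials in $2M$ variables. There are a Hahn field $K''\supset K'$ and $K$-algebra homomorphisms $\Theta_\eta:K'\to K''$, for $\eta>0$, such that*
$$\operatorname{val}(\Theta_\eta b-b)\ge\operatorname{val}b+\eta\qquad(b\in K')$$
*and*
$$\lim_{\eta\to0}\operatorname{val}f(x_\infty,\Theta_\eta x_\infty)=\lim_i\lim_j\operatorname{val}f(x_i,x_j)\qquad(f\in\mathcal F).$$

*Proof.* The field $K$ is spherically complete, so every finite-dimensional $K$-subspace of $K'$ has an orthonormal basis. We can therefore write
$$f(x,x_\infty)=\sum_la_l(x)\,b_l,$$
where $a_l\in O[x]$, and the $b_l\in O'$ have residues $\bar b_l$ that are linearly independent over $\kappa$. Then $\operatorname{val}f(x_i,x_\infty)=\min_l\operatorname{val}a_l(x_i)$. So the double limit equals
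$$\beta=\min_l\operatorname{val}a_l(x_\infty).$$

Let $\kappa_0\subset\kappa'$ be the field generated over $\kappa$ by the $\bar b_l$, for all $f\in\mathcal F$. Choose a transcendence basis $z_1,\dots,z_e$ of $\kappa_0$ over $\kappa$, and extend it to one of $\kappa'$. The partial derivatives $\partial_i=\partial/\partial z_i$ are commuting derivations of $\kappa'$. Their common field of constants in $\kappa_0$ is $\kappa$, because $\kappa$ is algebraically closed.

Let them act coefficientwise on $K'$. Put $K''=\kappa'(w_1,\dots,w_e)((T^{\mathbb R}))$, and define the Taylor homomorphism
$$\Theta_\eta b=\sum_{I\in\mathbb N^e}T^{\eta|I|}\,w^I\,\frac{\partial^Ib}{I!}.$$
It fixes $K$ and satisfies the first assertion. The monomials $w^I$ are linearly independent over $\kappa'$, so
$$\operatorname{val}f(x_\infty,\Theta_\eta x_\infty)=\min_I\Big(\eta|I|+\operatorname{val}\sum_la_l(x_\infty)\,\partial^Ib_l\Big)\ge\beta .$$
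This finishes the proof if $\beta=\infty$.

Otherwise, let $\bar a_l$ be the residue of $T^{-\beta}a_l(x_\infty)$. These residues are not all zero. By the Wronskian criterion [Ko, Ch. II, §1], linear independence of the $\bar b_l$ over the constants means that the vectors $(\partial^I\bar b_l)_l$ span the whole space. So $\sum_l\bar a_l\,\partial^I\bar b_l\ne0$ for some $I$. The minimum above is then at most $\beta+\eta|I|$. ∎

### 6.2 Complexes

Call a complex of $O$-modules *finite* if it is bounded and degreewise free of finite rank. Suppose that a finite complex $E$ becomes acyclic over $K$. By Smith normal form, it is a direct sum of two-term complexes $O\xrightarrow{T^c}O$. Let $\operatorname{ex}^qE$ be the least $c\ge 0$ with $T^cH^q(E)=0$.

The rank $r$ of $d^{q-1}$ is determined by the ranks of the terms of $E$. For $r\ge1$,
$$\operatorname{ex}^qE=\mathfrak m_r-\mathfrak m_{r-1}, \tag{6.1}$$
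where $\mathfrak m_i$ is the least valuation of an $i\times i$ minor of $d^{q-1}$, and $\mathfrak m_0=0$.

Let $\mathcal B$ be a strictly unital $A_\infty$ category over $O$ with finite morphism complexes. Twisted complexes over $\mathcal B$ are one-sided. Once their underlying objects are fixed, they are described by finitely many coordinates in $O$. The differential of $\hom(E,E')$ is polynomial in the coordinates of $E$ and $E'$.

Call $E$ and $E'$ *$c$-isomorphic* if there are closed degree zero morphisms in both directions whose composites are cohomologous to $T^c\,\mathrm{id}$.

**Lemma 6.3.** *Let $E$ and $E'$ be twisted complexes with the same underlying objects, whose coordinates are congruent modulo $T^\eta$. Suppose that $\hom(E,E)$ is acyclic over $K$, and that $\operatorname{ex}^q\hom(E,E)\le\varepsilon<\eta$ for $q=1,2$. Then $E\cong E'$.*

*Proof.* The complexes $\hom(E,E)$ and $\hom(E,E')$ have the same underlying graded module $M^*$, with differentials $d\equiv d'$ modulo $T^\eta$. The decomposition into two-term complexes gives a map $g$ of degree $-1$ with $dg+gd=T^\varepsilon$ on $M^1$.

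On the module $Z'$ of $d'$-cycles of degree one, we get $d'g=T^\varepsilon(1+R)$ with $R\equiv0$ modulo $T^{\eta-\varepsilon}$. So $1+R$ is an automorphism of $Z'$, and $T^\varepsilon Z'\subset d'M^0$.

Now $d'(\mathrm{id})=T^\eta z$ for some $z\in Z'$. Write $T^\varepsilon z=d'x$. Then $\mathrm{id}-T^{\eta-\varepsilon}x$ is a closed morphism $E\to E'$, congruent to the identity modulo the maximal ideal. Composition with it is an isomorphism $\hom(E'',E)\to\hom(E'',E')$ for every $E''$, because these modules are finite free. By the Yoneda lemma it is an isomorphism. ∎

### 6.3 Proof of Theorem C(1)

Suppose the assertion fails. Then there is a sequence of structures converging to the given one, such that the $\nu$-th carries a Thomas–Yau sequence as in the theorem with $\sum_i|H_1(L_i;\mathbb Z)|\ge\nu$.

**Step 1: sheaves.** Fix $\nu$. Perturb the structure very slightly so that the symplectic class is rational. Since $b_2(L_i)=0$, Moser's argument deforms the finitely many $L_i$ to Lagrangians for the new form. They still form a Thomas–Yau sequence, with volumes less than $v$.

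Choose $(W,\alpha)$ with $\ell$ rational. Its holonomy on each $L_i$ is finite, because $H_1(L_i;\mathbb Z)$ is finite. After dividing $W$ by a finite subgroup of $\mathbb T$, we may assume that all $L_i$ are Bohr–Sommerfeld and that $\ell\le1/\nu$.

We are now in setting (b), and one irrational $\delta$ serves for all large $\nu$. Each $L_i$ has $|H_1(L_i;\mathbb Z)|$ twists. List the twists of $L_1$, then those of $L_2$, and so on. Proposition 4.2 gives sheaves $F_1,\dots,F_\nu$.

The morphism $u=t_\ell$ factors through $t_c$ for every $c\in(0,\ell)$. So Proposition 4.2 shows that:

* $u$ kills $\mathrm{Hom}(F_i,F_j)$ for $i<j$;
* $u$ kills $\mathrm{Ext}^1(F_i,F_i)$ and $\mathrm{Ext}^2(F_i,F_i)$;
* $u^e\,\mathrm{id}_{F_i}$ is nonzero if $e\ell<\delta$, and zero if $e\ell\ge2\delta$.

For $m\le\nu$, let $E_{i,m}$ be the model of $F_i$ given by Proposition 5.2. Since $\ell\le1/m$, there are morphisms in both directions between $E_{i,m}$ and $F_i$ whose composites are $u^e$, with $e\ell\le C/m$.

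**Step 2: coordinates.** Torsion sheaves on $V$ form a $\mathbb C[u]$-linear dg category. Indeed, let $\mathbf 1$ be the proper direct image of $\mathbb C_{[0,\infty)}$ in $\mathbb T$. It is the unit of Tamarkin's symmetric monoidal convolution category of $\mathbb T$. Convolution with $\mathbf 1$ is the identity on torsion sheaves, and $u$ is induced by an endomorphism of $\mathbf 1$. This is the periodic form of the Novikov-linear structure in [IK].

Localize $\mathbb C[u]$ at $(u)$. Take a dg model of the full subcategory on $\bigcup_m\mathcal G_m$ whose morphism complexes are degreewise free. By Lemma 5.1, each morphism complex is the direct sum of a finite complex and a contractible one. We may arrange that the finite summands contain the identities. Their ranks and degrees are bounded in terms of the labels.

Homotopy transfer gives a strictly unital $A_\infty$ category with these finite morphism complexes. Each $E_{i,m}$ is a twisted complex over it, whose sequence of underlying objects belongs to a finite set depending only on $m$ and $v$.

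Make the flat base change $u\mapsto T^\ell$ to the valuation ring of $\mathbb C((T^{\mathbb R}))$. Put $\varepsilon_m=C/m$, with $C$ large and uniform. By Step 1, the following hold whenever the indices are at most $\nu$.

1. $T^C\,\mathrm{id}$ is exact on $E_{i,m}$.
2. $E_{i,m}$ and $E_{i,m'}$ are $\varepsilon_m$-isomorphic for $m'\ge m$.
3. $\operatorname{ex}^q\hom(E_{i,m},E_{i,m})\le\varepsilon_m$ for $q=1,2$.
4. $\operatorname{ex}^0\hom(E_{i,m},E_{i,m})\ge\delta-\varepsilon_m$.
5. $\operatorname{ex}^0\hom(E_{i,m},E_{j,m})\le\varepsilon_m$ for $i<j$.

**Step 3: two limits.** First let $\nu\to\infty$. Each rank and each sequence of underlying objects is constant along the ultrafilter. Apply Lemma 6.1 to all structure constants and coordinates.

The $A_\infty$ relations, the Maurer–Cartan equations, and the equations expressing (1) and (2) are polynomial identities, so they pass to the limit. By (1), the limiting morphism complexes between the models are acyclic over the fraction field. Conditions (3)–(5) then pass to the limit by (6.1).

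We obtain one category $\mathcal B$ over the valuation ring of a Hahn field $K$ with algebraically closed residue field. It has twisted complexes $E_{i,m}$, for all $i,m\ge1$, satisfying (1)–(5).

Now keep $\mathcal B$ fixed, and apply Lemma 6.1 again as $i\to\infty$. This gives twisted complexes $E_m$ over $O'$ satisfying (1)–(4).

**Step 4: the contradiction.** Fix $m$ with $5\varepsilon_m<\delta$. For almost all $i$ with respect to the ultrafilter, $E_{i,m}$ has the same underlying objects as $E_m$. Let $x_i$ be its coordinates.

Apply Lemma 6.2 to the minors of the differential $d^{-1}$ of the morphism complex between two twisted complexes of this shape. These minors are polynomials over $O$ in the two sets of coordinates. Since $\Theta_\eta$ fixes the structure constants of $\mathcal B$, it takes twisted complexes to twisted complexes and preserves (1) and (2). By (5) and (6.1), there is an $\eta>0$ such that, over $O''$,
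$$\operatorname{ex}^0\hom(E_m,\Theta_\eta E_m)\le2\varepsilon_m. \tag{6.2}$$

Having fixed $\eta$, choose $m'\ge m$ with $\varepsilon_{m'}<\eta$. The coordinates of $E_{m'}$ and $\Theta_\eta E_{m'}$ are congruent modulo $T^\eta$. By (3) and Lemma 6.3,
$$E_{m'}\cong\Theta_\eta E_{m'} .$$
By (2), it follows that $E_m$ and $\Theta_\eta E_m$ are $2\varepsilon_m$-isomorphic. Together with (6.2), this gives
$$\operatorname{ex}^0\hom(E_m,E_m)\le4\varepsilon_m<\delta-\varepsilon_m,$$
which contradicts (4). This proves Theorem C, and hence Theorems A and B. ∎
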